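# An effective critical exponent gap for Veech groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solan proved that a non-lattice Veech group in genus $g$ has critical exponent at most $1-\varepsilon_g$ for some $\varepsilon_g>0$. His proof gives no estimate of $\varepsilon_g$, and he asked for one. We prove that $\varepsilon_g\ge \exp(-\exp\exp(g^C))$ for an absolute constant $C$.

## 1. Introduction

Let $G=\mathrm{SL}_2(\mathbb R)$ act on the space $\mathcal H_g$ of unit-area translation surfaces of genus $g\ge2$. Write $\Gamma_x$ for the stabilizer of $x$ (its Veech group) and $\delta(\Gamma_x)$ for the critical exponent. Lattices have $\delta=1$.

**Previous results.** McMullen [Mc] and Hubert–Schmidt [HS] constructed infinitely generated Veech groups. Lehnert [L] proved $1/2<\delta<1$ for a family of Hubert–Schmidt examples. Rached [R, Question 1.3] asked whether critical exponents in a stratum can approach $1$.

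The best general result I know is due to Solan [So]: for each $g$ there is $\varepsilon_g>0$ such that every non-lattice $\Gamma_x$ has $\delta(\Gamma_x)\le1-\varepsilon_g$. His proof takes limits of measures and, as he points out, gives no control of $\varepsilon_g$. He poses the problem of estimating it. Our result gives an estimate in every genus.

**Theorem.** *There is an absolute constant $C$ such that, for every $g\ge2$ and every $x\in\mathcal H_g$, either $\Gamma_x$ is a lattice or*
$$\delta(\Gamma_x)\le 1-\exp\bigl(-\exp\exp(g^C)\bigr).$$

All estimates in the proof are effective. I have not computed $C$, and I do not expect the bound to be sharp.

**Method.** If $\delta$ is close to $1$, the orbit carries an almost invariant probability measure (§3). A parity argument shows that this measure stays away from certain invariant subvarieties that do not contain the orbit (§4). This yields a quantitative theorem of the fixed part, which forces the orbit to be closed (§5). The required Łojasiewicz inequalities are proved in §6.

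The model for §5 is the theorem of the fixed part of Griffiths, Deligne and Schmid, as used in Teichmüller dynamics by Möller [Mö] and Filip [Fi]. Deducing closedness from integrality follows McMullen and Solan.

**Quoted results.** Besides textbook analysis and algebraic geometry, we use the following.

* **(E1)** If a Fuchsian group has $\delta\ge1/2$, the bottom of the $L^2$ spectrum of its quotient is $\delta(1-\delta)$ (Elstrodt, Patterson, Sullivan [Su]).
* **(E2)** If $Gx$ is closed in its stratum, then $\Gamma_x$ is a lattice (Smillie; see [V]).
* **(E3)** Every $G$-orbit closure in a unit-area stratum is the support of a $G$-invariant probability measure [EMM].
* **(E4)** Every translation surface contains a cylinder [Ma].
* **(E5)** Consider a quantifier-free formula over $\mathbb R$ in $k$ variables, whose integer polynomials have number, degree and bit size at most $B\ge2$. One variable can be eliminated so that these three quantities are at most $B^{O(k)}$ [BPR, Chapter 14].

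We use (E3) only for an exact identity (Lemma 5), so it contributes no constant.

**Conventions.** The letters $C,c$ denote positive absolute constants that may change from line to line. With the same convention,
$$L_\epsilon=(g/\epsilon)^C\quad(0<\epsilon\le \tfrac12),\qquad D=\exp\exp(g^C).$$
Put $a_s=\mathrm{diag}(e^{s/2},e^{-s/2})$, and let $r_\theta\in \mathrm{SO}(2)$ be the rotation by $\theta$. A unit-area surface is *$\epsilon$-thick* if the length $\mathrm{sys}$ of its shortest saddle connection is at least $\epsilon$.

## 2. Hodge norms

Fix a stratum. Let $\mathcal T$ be the corresponding space of marked surfaces $(X,\omega)$ of arbitrary area, and let $\Sigma$ be the set of zeros. Put
$$H=H^1(X,\Sigma;\mathbb C),\qquad H_a=H^1(X;\mathbb C),\qquad n=\dim H<4g.$$
Let $p:H\to H_a$ be the projection. We write $y+v$ for a small displacement of $y\in\mathcal T$ by $v\in H$ in period coordinates.

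Let $\tilde E_y\subset H$ consist of the classes of holomorphic forms, and put $E_y=p\tilde E_y$. These subspaces vary holomorphically and are unchanged by scaling $\omega$. Let $j_y:H_a\to H$ send a class to the relative class of its harmonic representative. Give $H_a$ the Hodge norm and $\ker p=\mathbb C^\Sigma/\mathbb C$ the standard quotient norm. On $H$ set
$$\|v\|_y^2=\|pv\|_y^2+|v-j_ypv|^2 .$$
Linear maps carry Hilbert–Schmidt norms unless stated otherwise.

Let $x=(X,\omega)$ have area one. Put $T=\mathrm{span}([\omega],[\bar\omega])$ and $H^0=\{v:pv\perp pT\}$. The splitting $H=T\oplus H^0$ is orthogonal and is constant along $Gx$.

The surfaces $x_t=(1-|t|^2)^{-1/2}(\omega+t\bar\omega)$, $|t|<1$, parametrize the hyperbolic plane $\mathrm{SO}(2)\backslash Gx$. Use $j_x$ to write $H=E_x\oplus\bar E_x\oplus\ker p$, and choose conjugate orthonormal bases of the first two summands. Then
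$$\tilde E_{x_t}=\{(u,Z(t)u,R(t)u)\}.$$
Here $Z,R$ are holomorphic and vanish at $0$. The matrix $Z$ is symmetric and has operator norm less than $1$.

**Lemma 1.** *Let $x$ be $\epsilon$-thick.*

1. *The surface $x+v$ is defined whenever $\|v\|_x\le1/L_\epsilon$.*
2. *If $y\in Gx$ is at hyperbolic distance $r$ from $x$, then $\|\cdot\|_x$ and $\|\cdot\|_y$ differ by a factor of at most $L_\epsilon e^{Cr}$. Moreover, $\|\partial_s j_{a_sx}|_{s=0}\|\le L_\epsilon$.*
3. *For $v\in H^0$, we have $\bigl|\partial_s\|pv\|^2_{a_sx}|_{s=0}\bigr|\le(1-1/L_\epsilon)\|pv\|_x^2$.*

*Proof.* Call a disc *standard* if it is a cone disc of radius $\epsilon/2$ about a zero, or a Euclidean disc of radius $\epsilon/8$ containing no zero. Standard discs are embedded. Every ball of radius $\epsilon/16$ lies in the concentric half of a standard disc. Comparing areas gives $\operatorname{diam}X\le C/\epsilon$.

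On such a half disc, a primitive of a harmonic form $\alpha$ oscillates by at most $Cg\|\alpha\|$. Hence, for any path $\gamma$,
$$\Bigl|\int_\gamma\alpha\Bigr|\le L_\epsilon(1+|\gamma|)\|\alpha\|.\tag{1}$$

Delaunay triangles have sides at least $\epsilon$ and circumradius at most $C/\epsilon$, so their angles are at least $c\epsilon^2$. By (1), adding $v$ changes each edge by at most $L_\epsilon\|v\|_x$. This proves part 1.

The Hodge norms, and the flat lengths, at $x$ and $y$ differ by a factor of at most $e^{r/2}$. Apply (1) on both surfaces to the shortest paths on $x$ between zeros. This gives $\|j_y-j_x\|\le L_\epsilon e^{Cr}$, and hence the comparison of norms. In particular $|R(t)|\le L_\epsilon$ for $|t|\le1/2$. Cauchy's estimate bounds $R'(0)$ and hence the derivative of $j$. This proves part 2.

For part 3 we may take $v$ real. Write $pv=[\operatorname{Re}(f\omega)]$, with $f\omega$ holomorphic. With respect to flat area, $\int f=0$ and $\|pv\|^2=\int|f|^2$. Forni's variational formula [Fo] gives the derivative as $\int(\operatorname{Im}f)^2-\int(\operatorname{Re}f)^2$.

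Uniformize a standard disc by $|\zeta|<1$, so that $\omega$ is a multiple of $\zeta^k d\zeta$, and normalize its area to one. Write $f=\sum_{l\ge-k}c_l\zeta^l$. On this disc,
$$\int(f-c_0)^2=2\sum_{l=1}^kc_lc_{-l},\qquad \int|f-c_0|^2=\sum_{l\ne0}\frac{k+1}{k+1+l}|c_l|^2 .$$
The modulus of the first quantity is at most $\sqrt{1-(k+1)^{-2}}$ times the second. Therefore
$$\int|f-c_0|^2\le4(k+1)^2\int(\operatorname{Im}f)^2$$
on the disc.

Cover $X$ by $C\epsilon^{-2}$ standard discs, linked by overlaps of area at least $c\epsilon^2$. Comparing the constants $c_0$ along overlaps and using $\int_X f=0$ gives $\int_X|f|^2\le L_\epsilon\int_X(\operatorname{Im}f)^2$. The same holds for $if$. This proves part 3. ∎

## 3. An almost invariant measure

Fix a marked unit-area surface $x_0$, and suppose that
$$\delta(\Gamma_{x_0})>1-h^2,\qquad 0<h<1/2.$$
We will prove that its orbit in the stratum is closed if $h\le2^{-D}$. By (E2), this implies the Theorem.

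The affine group of $x_0$ acts on $Gx_0\subset\mathcal T$ and on $H$. Functions on $Gx_0$ invariant under this group descend to $\mathcal O=G/\Gamma_{x_0}$.

By (E1), there is a smooth, compactly supported, $\mathrm{SO}(2)$-invariant real function $\phi$ on $\mathcal O$ with $\|\phi\|_2=1$ and $\|\nabla\phi\|_2\le h$. Let $\mu$ be $\phi^2$ times Haar measure. Since $\|\phi\circ a_s-\phi\|_2\le|s|h$, every bounded measurable $\Psi$ satisfies
$$\Bigl|\int(\Psi\circ a_s-\Psi)\,d\mu\Bigr|\le2|s|h\|\Psi\|_\infty.\tag{2}$$

We need non-divergence with explicit dependence on $g$. The geometric step below is in the style of Kerckhoff–Masur–Smillie [KMS].

**Lemma 2.** $\mu(\mathrm{sys}<\epsilon)\le Cg\,(\epsilon^{1/(48g)}+h)$.

*Proof.* Build a triangulation $\gamma_1,\dots,\gamma_m$, where $m\le12g$, by repeatedly adding a shortest new saddle connection that crosses no previous one. For any saddle connection $\gamma$, put
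$$I_\gamma=\log\inf\{|\beta|/|\gamma|:\ \beta\text{ is a saddle connection crossing }\gamma\}.$$
If $I_\gamma>0$, then $\gamma$ is one of the $\gamma_i$. Each $I_\gamma$ is $1$-Lipschitz along $a_s$.

Define $S$ by $e^S=c\epsilon^{-1/(12g)}$. We may assume that $S$ is large, since otherwise the lemma is trivial. We claim that if $\mathrm{sys}<\epsilon$, then some $I_\gamma\ge S$.

Since $|\gamma_m|\ge c/\sqrt g$, there is $k$ with $|\gamma_{k+1}|\ge(e^S+2)|\gamma_k|$. Call $\gamma_1,\dots,\gamma_k$ short. Cut along the short edges, and take a resulting piece $\Omega$ that contains an edge which is not short.

All boundary angles of $\Omega$ are at least $\pi$. Indeed, at a smaller corner, sweep out the Euclidean triangle spanned by its two sides. If the sweep meets another zero, we obtain a new saddle connection of length at most $|\gamma_k|$ crossing no short edge, which is impossible. Otherwise the third side has length at most $2|\gamma_k|$ and crosses no short edge, so it is short. Then $\Omega$ is this triangle, which is also impossible.

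The boundary lines of the CAT(0) universal cover of $\Omega$ are therefore convex. Let $\gamma$ be a boundary edge, and let $\beta$ cross it. Follow $\beta$ into $\Omega$ until it next meets the boundary or a zero. The endpoints of the lifted arc do not lie on the same boundary line. Slide them along edges to vertices, and tighten the path. The resulting geodesic contains a non-boundary saddle connection. Thus $|\gamma_{k+1}|\le|\beta|+2|\gamma_k|$, proving the claim.

Let $\chi(I)=\min(1,e^{(I-S)/4})-e^{-S/4}$ for $I>0$, and let $\chi(I)=0$ otherwise. Then $0\le\chi'\le(\chi+e^{-S/4})/4$. Put
$$\Psi=\sum_\gamma\chi(I_\gamma)\cos2\theta_\gamma,$$
where $\theta_\gamma$ is the angle of $\gamma$ with the horizontal. Along $a_s$, the derivative of $\cos2\theta_\gamma$ is $\sin^22\theta_\gamma$, whose rotational average is $1/2$. Divide (2) by $s$ and let $s\to0$. We obtain
$$\tfrac14\int\sum_\gamma\chi(I_\gamma)\,d\mu\le \tfrac14me^{-S/4}+2mh .$$
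The claim now gives the lemma. ∎

## 4. Isolation

Consider three vector spaces $\mathbb V_i$, each with a holomorphically varying subspace $\mathcal F_y$:

* $\mathbb V_1=H_a$, with $\mathcal F_y=E_y$;
* $\mathbb V_2=\operatorname{End}H_a$, with $\mathcal F_y=\{A:AE_y\subset E_y\}$;
* $\mathbb V_3=\operatorname{Hom}(H_a,H)$, with $\mathcal F_y=\{\Phi:\Phi E_y\subset\tilde E_y\}$.

Put $\mathcal K_i=\bigcap_{y\in Gx_0}\mathcal F_y\subset\mathbb V_i$.

In the coordinates centred at $x\in Gx_0$, the subspace $\mathcal F_{x_t}$ is the kernel of a linear map $\Phi\mapsto s_\Phi(t)$. In the three cases this map is
$$\begin{aligned}
(u,u')&\mapsto u'-Zu,\\
A=\begin{pmatrix}P&S\\Q&P'\end{pmatrix}&\mapsto Q+P'Z-ZP-ZSZ,\\
\Phi&\mapsto\bigl(s_A,\ \beta+\beta'Z-R(P+SZ)\bigr).
\end{aligned}\tag{3}$$
In the last line, $A=p\Phi$, and $(\beta,\beta')$ is the $\ker p$ component of $\Phi$. Each map has a right inverse independent of $t$: the inclusion of the block $u'$, $Q$, or $(Q,\beta)$, respectively.

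**Proposition 3.** *Suppose $h\le 2^{-D}$. There are $\epsilon_1\ge\exp(-g^C)$ and an $\mathrm{SO}(2)$-invariant set $\mathcal G\subset\mathcal O$ of $\epsilon_1$-thick surfaces, with $\mu(\mathcal G)\ge1/2$, such that*
$$\operatorname{dist}_x(\Phi,\mathcal K_i)\le\rho^{-D}\max_{|t|\le\rho}|s_\Phi(t)|$$
*for all $x\in\mathcal G$, $i\in\{1,2,3\}$, $\Phi\in\mathbb V_i$ and $0<\rho\le1/4$.*

### The exceptional loci

Fix $i$, and put $r=\operatorname{codim}\mathcal K_i$. We may assume $r>0$. For $(y,\xi)\in\mathcal L:=\mathcal T\times H$, let $\mathcal K(y,\xi)$ consist of the vectors lying in $\mathcal F_{y+t\xi}$ for all small $t$. Define
$$Y_0=\{(y,\xi):\operatorname{codim}\mathcal K(y,\xi)<r\},\qquad Y_{k+1}=\operatorname{Sing}Y_k.$$
The set $Y_0$ is complex analytic, since it is defined by the vanishing of minors of Taylor coefficients in $t$. By dimension, $Y_{2n+1}=\emptyset$.

The group $\mathrm{GL}_2(\mathbb C)$ acts locally on $\mathcal L$ by taking linear combinations of $[\omega_y]$ and $\xi$. Scale invariance of $\mathcal F$ and the identity theorem show that $\mathcal K(y,\xi)$ is constant on local orbits. Thus every $Y_k$ is invariant under this local action. It is also invariant under mapping classes.

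For $x\in Gx_0$, put $N=\mathbb C^2\otimes H^0$, with the norm at $x$. For small $w=(w_1,w_2)\in N$, set
$$\iota_x(w)=(x+w_1+iw_2,\ [\bar\omega]+w_1-iw_2),\qquad Y_k^x=\iota_x^{-1}(Y_k).$$
This slice is transverse to the local orbits. The action of $a_s$ or $r_\theta$ takes the slice at $x$ to the slice at the image of $x$, acting on the factor $\mathbb C^2$.

Fix $\epsilon\ge\exp(-g^C)$. For $\epsilon$-thick $x$, use slices of a fixed radius $r_0=1/L_\epsilon$, and put
$$d_k(x)=\min\bigl(r_0,\operatorname{dist}(0,Y_k^x)\bigr).$$
This function is $\mathrm{SO}(2)$-invariant. It is **positive**, because $\mathcal K(\iota_x(0))=\mathcal K_i$. If $x$ and $a_1x$ are both $\epsilon$-thick, Lemma 1 shows that $d_k(x)$ and $d_k(a_1x)$ differ by a factor of at most $L_\epsilon$.

The next proposition does not involve $\mu$. It is proved in §6.

**Proposition 4.** *Let $x\in Gx_0$ be $\epsilon$-thick, and let $0<\eta,\rho\le1/4$.*

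*(a) If $d_0(x)\ge\eta$, then for all $\Phi\in\mathbb V_i$,*
$$\operatorname{dist}_x(\Phi,\mathcal K_i)\le(\eta\rho)^{-D}\max_{|t|\le\rho}|s_\Phi(t)|.$$

*(b) If $d_{k+1}(x)\ge\eta$, then any $w,w'\in Y_k^x$ of norm at most $\eta^D$ are smooth points. The orthogonal projections onto their tangent spaces satisfy*
$$\|\mathrm{pr}_w-\mathrm{pr}_{w'}\|\le\eta^{-D}|w-w'|,\qquad |(1-\mathrm{pr}_w)(w'-w)|\le\eta^{-D}|w-w'|^2.$$

### Proof of Proposition 3

Use Lemma 2 to choose $\epsilon_1=\exp(-g^{C_1})$ with $\mu(\mathrm{sys}<\epsilon_1)\le1/4$. Let $\epsilon=\exp(-g^{C_2})<\epsilon_1$. The constant $C_2$ will depend only on $C_1$.

**Step 1: a monotone quantity.** On $H^0$, use the Hermitian form
$$\mathfrak q_y(v)=\|pv\|_y^2+\kappa^2|v-j_ypv|^2.$$
By Lemma 1, we can choose $\kappa\ge1/L_\epsilon$ so that, for $\epsilon$-thick $x$ and $0\le s\le1$,
$$|\partial_s\mathfrak q_{a_sx}|\le(1-\vartheta(x))\,\mathfrak q_{a_sx}.$$
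Here $\vartheta(x)=1/L_{\epsilon_1}$ if $x$ is $\epsilon_1$-thick, and $\vartheta(x)=0$ otherwise.

For a complex subspace $U\subset N$, put
$$\psi(x,U)=\operatorname{tr}(\mathrm{pr}_U\,\mathrm{pr}_+).$$
Here $\mathrm{pr}_+(w_1,w_2)=(w_1,0)$, and $\mathrm{pr}_U$ is orthogonal for $\mathfrak q_x\oplus\mathfrak q_x$.

Consider the forms $q^+=e^s\mathfrak q_{a_sx}(w_1)$ and $q^-=e^{-s}\mathfrak q_{a_sx}(w_2)$ on $U$. They satisfy $\pm\dot q^\pm\ge\vartheta q^\pm$, and
$$\psi(a_sx,a_sU)=\operatorname{tr}\bigl((q^++q^-)^{-1}q^+\bigr).$$
At a given time, choose a basis in which $q^+=B$ and $q^-=1-B$. Then
$$\dot\psi=\operatorname{tr}((1-B)\dot q^+)-\operatorname{tr}(B\dot q^-)\ge2\vartheta\operatorname{tr}B(1-B)\ge\vartheta\operatorname{dist}(\psi,\mathbb Z).$$
Consequently,
$$\psi(a_1x,a_1U)-\psi(x,U)\ge\tfrac12\vartheta(x)\operatorname{dist}(\psi(x,U),\mathbb Z).\tag{4}$$

On the other hand,
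$$\psi(r_\theta x,r_\theta U)=\tfrac12\dim U+b_1\cos2\theta+b_2\sin2\theta,\qquad |b_1|,|b_2|\le Cg.$$
This function is $Cg$-Lipschitz and takes the value $\frac12\dim U$. Thus, **if $\dim U$ is odd**,
$$\frac1{2\pi}\int_0^{2\pi}\operatorname{dist}(\psi(r_\theta x,r_\theta U),\mathbb Z)\,d\theta\ge c/g.\tag{5}$$

**Step 2: scales.** In Steps 2 and 3, fix $D$ as in Proposition 4, and fix $L=L_\epsilon$ bounding the ratios of the $d_k$ under $a_1$. Put $\eta_{2n+1}=r_0/L^2$. By the pigeonhole principle, choose successively
$$\eta_k\in[\eta_{k+1}^{3D}L^{-6/\epsilon},\ \eta_{k+1}^{3D}]$$
so that the $\epsilon$-thick points with $d_k\in[\eta_k/L,L\eta_k]$ have measure at most $\epsilon$. There are at most $8g$ steps, so $\log(1/\eta_0)\le\exp\exp(g^C)$. Set
$$B_k=\{\mathrm{sys}\ge\epsilon,\ d_k<\eta_k,\ d_{k+1}\ge\eta_{k+1}\}.$$
The set of $x\in B_k$ with $a_1x\notin B_k$ has measure at most $\mu(\mathrm{sys}<2\epsilon)+2\epsilon$.

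**Step 3: parity.** For $x\in B_k$, let $w(x)\ne0$ be a point of $Y_k^x$ nearest to $0$. It is orthogonal to the tangent space $U_x=T_{w(x)}Y_k^x$. It is unique, by the second inequality of Proposition 4(b). Put
$$U'_x=U_x\oplus\mathbb Cw(x).$$
Both subspaces are $\mathrm{SO}(2)$-equivariant, and one of them has odd dimension.

Suppose that $x,a_1x\in B_k$. Then $a_1w(x)$ and $w(a_1x)$ both lie in $Y_k^{a_1x}$, and their norms are comparable within a factor $L_\epsilon$. By Proposition 4(b), the subspaces $a_1U_x$ and $a_1U'_x$ are within $L_\epsilon\eta_{k+1}^{-D}\eta_k$ of $U_{a_1x}$ and $U'_{a_1x}$, respectively. The resulting total error in $\psi$ is less than $\epsilon$.

Apply (2) to the function equal to $\psi(x,U_x)+\psi(x,U'_x)$ on $B_k$ and to $0$ elsewhere. It takes values in $[0,Cg]$. Using (4), (5), Step 2 and Lemma 2, we get
$$\frac{c}{gL_{\epsilon_1}}\,\mu\bigl(B_k\cap\{\mathrm{sys}\ge\epsilon_1\}\bigr)\le Cg^2(\epsilon^{1/(48g)}+h).$$
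For sufficiently large $C_2$, the measure on the left is at most $1/(100g)$.

Remove these sets from $\{\mathrm{sys}\ge\epsilon_1\}$, for all $k$ and all three values of $i$. The remaining set $\mathcal G$ has measure at least $1/2$. On it, $d_0\ge\eta_0$ for each $i$. Proposition 4(a) finishes the proof. ∎

## 5. The fixed part, and proof of the Theorem

Call a tensor *invariant* if the affine group of $x_0$ fixes it. Put $F=\mathcal K_1\oplus\overline{\mathcal K_1}$, and let $\pi_F$ be the symplectic projection onto $F$. It is real and invariant. At every $y\in Gx_0$, it is Hodge-orthogonal and preserves $E_y$. The Hodge norm on $F$ is constant. Taking symplectic orthogonals in the definition of $\mathcal K_1$ gives
$$\sum_{y\in Gx_0}E_y=\mathcal K_1\oplus F^\perp.\tag{6}$$

The next lemma is a case of Filip's semisimplicity theorem [Fi]. We include a proof that applies to our particular orbit.

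**Lemma 5.** *The orthogonal projections of $\mathbb V_2$ onto $\mathcal K_2$ and onto $p\mathcal K_3$ do not depend on $y\in Gx_0$. In particular, they take invariant tensors to invariant tensors.*

*Proof.* Define the spaces $\mathcal K_i$ for every orbit in the orbit closure $\mathcal M$. Their dimensions are upper semicontinuous and $G$-invariant. The set $\mathcal M^\circ$ on which all three dimensions are minimal is therefore open and invariant, and it contains our dense orbit. On $\mathcal M^\circ$ the $\mathcal K_i$ are continuous subbundles. So is $p\mathcal K_3$, since by (6) the kernel of $p$ on $\mathcal K_3$ has dimension $\dim\mathcal K_1\cdot\dim\ker p$.

Let $U$ be $\mathcal K_2$ or $p\mathcal K_3$, and let $\mathrm{pr}$ be its orthogonal projection at $x\in\mathcal M^\circ$. Relative to the Hodge form at $x$, the form at $x_t$ is
$$(1-\mathcal S)(1+\mathcal S)^{-1},\qquad \mathcal S=\begin{pmatrix}0&Z^*\\Z&0\end{pmatrix}.$$
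The induced form on $\mathbb V_2$ is $e^{\mathcal A}+O(|t|^3)$, where $\mathcal A=-2\operatorname{ad}\mathcal S$ is self-adjoint and harmonic in $t$. The logarithm of the Gram determinant of a fixed basis of $U$ is thus
$$\text{const}+\operatorname{tr}(\mathrm{pr}\,\mathcal A)+\tfrac12\|(1-\mathrm{pr})\mathcal A\,\mathrm{pr}\|^2+O(|t|^3).\tag{7}$$

Its first two derivatives along $a_s$ are well-defined functions on $\mathcal M^\circ$. They are bounded, by Cauchy's estimates for $Z$. Hence the second derivative has integral zero for the invariant measure in (E3). Averaging over rotations, the Laplacian also has integral zero.

By (7), the Laplacian is nonnegative. It is continuous, so it vanishes everywhere on $\mathcal M^\circ$. By (7) again, the first derivatives of the metric preserve $U$ and $U^\perp$. Therefore $U^\perp$ is constant along orbits. ∎

**Lemma 6.** *Suppose $h\le2^{-D}$. Let $\Phi\ne0$ be an invariant tensor in $\mathbb V_2$ or $\mathbb V_3$. Let $\nu$ be a continuous $\mathrm{SO}(2)$-invariant function on $\mathcal O$ with $\frac12\|\Phi\|_x\le\nu(x)\le2\|\Phi\|_x$.*

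*Suppose that for every centre $x$ there are a holomorphic vector function $\mathbf f(t)$ and antiholomorphic linear maps $\mathcal Z(t)$, of operator norm at most $2$, such that*
$$\nu(x)=|\mathbf f(0)|,\qquad \nu(x_t)^2\ge|\mathbf f(t)|^2+|\mathcal Z(t)\mathbf f(t)|^2.$$

*Then there are $x\in\mathcal G$, $\rho\ge\exp(-g^C)$ and a scalar function $f$ with $|f|\le3/2$ such that*
$$|\mathbf f(t)-f(t)\mathbf f(0)|+|\mathcal Z(t)\mathbf f(0)|\le\exp(g^C)\,h^{1/4}\nu(x)\qquad(|t|\le\rho/2).$$

*Proof.* For $x\in\mathcal G$, Lemma 1 gives $\nu(x_t)\le L_{\epsilon_1}\nu(x)$ on $|t|\le1/2$. Put $f=\langle\mathbf f,\mathbf f(0)\rangle/\nu(x)^2$. By Cauchy's estimate, we can fix $\rho=1/L_{\epsilon_1}\le1/4$ so that $|f-1|\le1/2$ on $|t|\le\rho$.

For any $x\in\mathcal O$, let $\mathcal D(x)$ be the mean of $\log(\nu(x_t)/\nu(x))$ on $|t|=\rho$. Subharmonicity of $\log|\mathbf f|$ gives $\mathcal D\ge0$. We will show that $\mathcal D$ is small somewhere on $\mathcal G$.

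Put $\epsilon_2=h^{48g}$ and $M=Cg\log(1/h)$. By Lemma 1, the $C$-Lipschitz function
$$x\mapsto\inf_{y\ \epsilon_2\text{-thick}}\bigl(\log\nu(y)+C\operatorname{dist}(x,y)\bigr)$$
is within $M$ of $\log\nu$ on the $\epsilon_2$-thick part. Let $u$ equal $\log\nu$ on that part, and equal this Lipschitz function elsewhere. With $s=2\operatorname{artanh}\rho$, the function $\Psi=u\circ a_s-u$ is bounded by $CM$.

We have $\Psi(r_{\pi/2}a_sx)=-\Psi(x)$. Rotation invariance of $\mu$ and (2) therefore give $|\int\Psi\,d\mu|\le CMh$. On the $2\epsilon_2$-thick part, the rotational average of $\Psi$ is $\mathcal D$. The complement has measure at most $Cgh$, by Lemma 2. Hence $\int_{\mathcal G}\mathcal D\,d\mu\le CgMh$, and some $x\in\mathcal G$ has $\mathcal D(x)\le\sqrt h$.

Normalize $\nu(x)=1$. The mean of $\log|f|$ on $|t|=\rho$ is zero, and
$$|\mathbf f-f\mathbf f(0)|^2+|\mathcal Z\mathbf f|^2\le\nu^2-|f|^2\le2\nu^2\log(\nu/|f|).$$
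Since $|f|\ge1/2$, both $\mathbf f-f\mathbf f(0)$ and $\mathcal Z\mathbf f(0)$ have mean square at most $L_{\epsilon_1}\sqrt h$ on this circle. The first is holomorphic and the second is antiholomorphic. Cauchy's formula gives the result. ∎

**Proposition 7.** *Suppose $h\le2^{-D}$, with a sufficiently large absolute constant in $D$.*

*(a) If $A\in\mathbb V_2$ is invariant, then $A-\pi_FA\pi_F$ preserves $E_y$ and $\bar E_y$ for all $y\in Gx_0$. Moreover, $A$ commutes with $\pi_F$.*

*(b) If $\Phi\in\mathbb V_3$ is invariant and $\Phi\pi_F=0$, then $\Phi\in\mathcal K_3$.*

*Proof.* Call a quantity *negligible* if it is bounded by $2^Dh^{1/4}$, with $D$ independent of $h$. At the end we take $h$ small enough that the finitely many negligible quantities below are less than $1/100$. This is a condition of the stated form.

(a) Replace $A$ by the component of $A-\pi_FA\pi_F$ orthogonal to $\mathcal K_2$. It is invariant by Lemma 5. It satisfies $\pi_FA\pi_F=0$, because $B\mapsto\pi_FB\pi_F$ is an orthogonal projection preserving $\mathcal K_2$. We show that this new $A$ is zero.

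Suppose not. In the notation of (3), the number
$$\mathfrak h=|P|^2+|P'|^2-|Q|^2-|S|^2$$
is independent of the centre. Indeed, it equals $\operatorname{tr}(AA^\dagger)$, where $\dagger$ is the adjoint for the Hermitian intersection form. Put $\nu^2=|\mathfrak h|+|Q|^2+|S|^2$.

The norm of the block $Q$ at $x_t$ is
$$|(1-ZZ^*)^{-1/2}s_A(1-Z^*Z)^{-1/2}|.$$
Its square is at least $|s_A|^2+|Z^*s_A|^2+|s_AZ^*|^2$. The same holds for $S$, with $\bar A$ in place of $A$. Lemma 6 therefore applies with
$$\mathbf f=(|\mathfrak h|^{1/2},s_A,s_{\bar A}),\qquad \mathcal Z(c,s,s')=(Z^*s,\,sZ^*,\,Z^*s',\,s'Z^*).$$

At the resulting point $x\in\mathcal G$, normalize $\nu(x)=1$. Then $Z\bar Q$ and $ZQ^*$ are negligible on $|t|\le\rho/2$. Apply Proposition 3 for $\mathbb V_1$ to the columns of $\bar Q$ and $Q^*$. It shows that $(1-\pi_F)Q$ and $Q(1-\pi_F)$ are negligible. Since $\pi_FQ\pi_F=0$, the block $Q$ is negligible.

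By Lemma 6, $s_A(t)$ is then negligible on $|t|\le\rho/2$. Proposition 3 for $\mathbb V_2$ shows that $\operatorname{dist}(A,\mathcal K_2)=\|A\|$ is negligible. This contradicts $\nu(x)=1$.

Thus $A-\pi_FA\pi_F\in\mathcal K_2$ for every invariant $A$. Applying this also to $\bar A$ proves the first assertion. An operator preserving all $E_y$ and $\bar E_y$ preserves $F$, and by (6) it preserves $F^\perp$. This proves the second assertion.

(b) Let $A_1$ be the orthogonal projection of $p\Phi$ onto $p\mathcal K_3$. It is invariant by Lemma 5. It satisfies $A_1\pi_F=0$, because right multiplication by $\pi_F$ is an orthogonal projection preserving $p\mathcal K_3$.

There is consequently $\Phi_1\in\mathcal K_3$ with $p\Phi_1=A_1$ and $\Phi_1\pi_F=0$. By (6) it is unique, so it is invariant. Subtracting $\Phi_1$, we may assume that $A=p\Phi$ is orthogonal to $p\mathcal K_3$. We show that $\Phi=0$.

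Suppose not. By (a), $s_A=0$ and $Q=S=0$ at every centre. In particular, $\|A\|$ is constant. Put $b_\Phi=\beta+\beta'Z-RP$. Then
$$\|\Phi\|_{x_t}^2=\|A\|^2+|b_\Phi(1-Z^*Z)^{-1/2}|^2+|b_{\bar\Phi}(1-Z^*Z)^{-1/2}|^2.$$
Apply Lemma 6 with
$$\nu=\|\Phi\|,\qquad \mathbf f=(\|A\|,b_\Phi,b_{\bar\Phi}),\qquad \mathcal Z(c,b,b')=(bZ^*,b'Z^*),$$
and normalize $\nu(x)=1$.

Then $Z\beta^*$ is negligible. Proposition 3 for $\mathbb V_1$, together with $\beta\pi_F=0$, shows that $\beta$ is negligible. The same argument for $\bar\Phi$ shows that $\beta'$ is negligible. By Lemma 6, $s_\Phi=(0,b_\Phi)$ is negligible on $|t|\le\rho/2$.

Proposition 3 for $\mathbb V_3$ now puts $\Phi$ at negligible distance from $\mathcal K_3$. Since $A\perp p\mathcal K_3$, the norm of $A$ is negligible too. This contradicts $\|\Phi\|_x=1$. ∎

### Proof of the Theorem

Assume $h\le2^{-D}$. Let $\Phi_0:H_a\to H$ be the symplectic projection onto $pT$, followed by the inverse of $p|_T$. It is invariant and has image $T$. The affine group acts integrally, so every conjugate $\Phi_0^\sigma$, for $\sigma\in\operatorname{Aut}(\mathbb C)$, is also invariant.

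We claim that $\Phi_0^\sigma\pi_F=0$. By Proposition 7(a), the symplectic projection onto $pT^\sigma$ commutes with $\pi_F$. A symplectic plane is not an orthogonal sum of two lines. Hence $pT^\sigma$ lies either in $F$ or in $F^\perp$.

Let $\gamma$ be the core curve of a cylinder, given by (E4). Its modulus is unbounded along $Gx_0$, and
$$|v(\gamma)|^2\le\|v\|_y^2/\text{modulus}.$$
The norm on $F$ is constant, so $F$ annihilates $\gamma$. But $pT$ does not annihilate the integral class $\gamma$, and therefore neither does $pT^\sigma$. Thus $pT^\sigma\subset F^\perp$, proving the claim.

By Proposition 7(b), both $\Phi_0^\sigma$ and its complex conjugate lie in $\mathcal K_3$. Hence, for every $y\in Gx_0$, we have $\Phi_0^\sigma=j_yp\Phi_0^\sigma$, and $p\Phi_0^\sigma$ preserves the Hodge decomposition. It follows that $\|\Phi_0^\sigma\|_y$ is constant on $Gx_0$.

The span of the conjugates is $\operatorname{Aut}(\mathbb C)$-stable, so it is defined over $\mathbb Q$. Choose an integral basis $\Phi_1,\dots,\Phi_e$ of this span. Each $\Phi_l$ has bounded norm on $Gx_0$.

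Let $y$ be a limit point of the orbit in the stratum. Choose a marking of $y$, elements $g_k\in G$, and mapping classes $m_k$ so that $y_k=m_kg_kx_0\to y$ in $\mathcal T$. The integral tensors $m_k\Phi_l$ have bounded norm at $y$. After passing to a subsequence, they are independent of $k$. Then $m_k\Phi_0$ is independent of $k$, and so is its image, which is the tautological plane of $y_k$.

The periods of $y_k$ are therefore obtained from those of $y$ by real matrices tending to the identity. These matrices have determinant one, because the areas agree. Since periods are local coordinates, $y_k\in Gy$ for large $k$. Thus the orbit is closed, and (E2) shows that $\Gamma_{x_0}$ is a lattice.

A non-lattice Veech group must therefore satisfy $\delta\le1-2^{-2D}$, which is the asserted bound. ∎

## 6. Proof of Proposition 4

### 6.1. Quantitative compactness

Call a set or function *definable* if it is described over $(\mathbb R,+,\cdot,<,0,1)$ by a formula without parameters, of length at most $\exp(g^C)$, whose quantifier depth and number of free variables are at most $g^C$.

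We may take distances, derivatives, tangent spaces, and loci where a set is a $C^1$ submanifold. Each operation adds at most $g^C$ to the depth and multiplies the length by at most $g^C$. So definability survives $g^C$ such operations. For a complex analytic set, the $C^1$ locus is the regular locus.

**Lemma 8.** *A definable nondecreasing function $\varphi:[2,\infty)\to[0,\infty)$ satisfies $\varphi(\tau)\le\tau^D$.*

*Proof.* Eliminate quantifiers from the inside out using (E5). The graph has empty interior, so it lies in the zero set of a nonzero integer polynomial $\mathsf P$ of degree and bit size at most $D$. Choose an integer $\tau'\in[\tau,\tau+D+2]$ with $\mathsf P(\tau',\cdot)\not\equiv0$. Cauchy's root bound, applied to $\varphi(\tau')$, gives the result. ∎

We apply this lemma to the best constant in definable estimates. If compactness shows that the constant is finite for each value of a size parameter $\tau$, then it is at most $\tau^D$.

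### 6.2. An algebraic model

Let $\mathcal Q$ be the space of isomorphism classes of the following data.

1. A surface $(X,\omega)$ in the stratum, of any area, with ordered zeros $o_l$.
2. A function $\lambda$ of degree $8g$ with a single pole $q\notin\Sigma$, and a coordinate $\zeta$ at $q$ with $\lambda=\zeta^{-8g}$. The finite critical points are simple and ordered. Their values and the values $\lambda(o_l)$ are all distinct; denote the combined list by $(z_k)$.
3. Forms $\alpha_1,\dots,\alpha_n$, holomorphic off $q$ and with pole order at most $8g$. We require that:
   * $\alpha_1=\omega$, and $\alpha_1,\dots,\alpha_g$ are holomorphic;
   * $\alpha_1,\dots,\alpha_{2g}$ give a symplectic basis for $(2\pi i)^{-1}$ times the cup product;
   * $\alpha_{2g+j}=df_j$, with $f_j(o_l)=\delta_{jl}$, for $1\le j<|\Sigma|$.
4. A vector $b\in\mathbb C^n$.

By Riemann–Roch, forms with this pole bound represent every class in $H$. The classes $[\alpha_j]$ give an isomorphism $\Pi:\mathbb C^n\to H$. In this frame, each $\mathcal F$ is a fixed coordinate subspace.

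The space $\mathcal Q$ is a complex manifold. After a local choice of marking, the map
$$\mathcal Q\to\mathcal L,\qquad u\mapsto((X,\omega),\Pi b)$$
is a holomorphic submersion. Indeed, after $q$ is chosen, $\lambda$ ranges over an open subset of a vector bundle. The remaining choices are finite choices, adapted frames, and points of affine bundles.

Let $\hat Y_k\subset\mathcal Q$ be the preimage of $Y_k$. Then $\hat Y_{k+1}=\operatorname{Sing}\hat Y_k$. Put $\Theta=\Pi^{-1}d\Pi$; this does not depend on the marking.

**Lemma 9.** *The numbers $z_k$ and $(z_k-z_l)^{-1}$, the vector $b$, and the first $g^C$ Laurent coefficients of the $\alpha_j$ in $\zeta$ embed $\mathcal Q$ as a closed submanifold of $\mathbb C^m$, with $m\le g^C$. Both $\mathcal Q$ and $\Theta$ are definable.*

*Proof.* **Embedding.** The covers in item 2, with their marked points, form a Hurwitz space. It is a finite unramified cover of the configuration space of the $z_k$. Forms with the given pole bound make up a vector bundle over it, and their Laurent coefficients embed this bundle in a trivial bundle.

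The remaining conditions are closed. In particular, the symplectic condition forces $\alpha_1\ne0$, so it suffices to require that $\alpha_1$ vanish to at least the prescribed orders. Our map is therefore a proper immersion.

Put $f=\omega/d\lambda$. The monodromy of $\lambda$ is transitive and generated by transpositions, so it is the full symmetric group. Also $f\notin\mathbb C(\lambda)$, since a nonzero holomorphic form is not pulled back from $\mathbb P^1$. Hence $\mathbb C(X)=\mathbb C(\lambda,f)$.

Two different such series $f(\zeta)$ differ by order $Cg^2$, because their difference has degree at most $Cg^2$ on a component of the fibre product. So the coordinates determine the function field inside $\mathbb C((\zeta))$. They then determine all the other data. This proves injectivity.

**Definability of $\mathcal Q$.** Quantify over the irreducible equation $\mathsf P(\lambda,f)=0$, which has degree at most $Cg$. By the trace formula for the basis $1,f,\dots,f^{8g-1}$, any function on $X$ of degree at most $g^C$ is a quotient of polynomials in $\lambda,f$ of degree at most $g^{C'}$.

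Points of $X$ are represented by Puiseux roots of $\mathsf P$. The discriminant bounds the contact between distinct roots by $g^C$. By Newton's lemma, their truncations to any order $g^C$ are exactly the truncations of approximate roots of a sufficiently high order $g^{C'}$.

Thus points, functions of bounded degree, their values and orders, and the required Laurent coefficients can all be described with $g^C$ variables. The finitely many possible orders and ramification indices are handled by disjunctions. The genus is specified by Riemann–Hurwitz, and cup products are given by residues at $q$. This expresses all the conditions in items 1–4.

**Definability of $\Theta$.** Given a tangent vector to $\mathcal Q$, let $\dot\alpha_j$ be the derivative at constant $\lambda$. It has at most double poles at the finite critical points, and a pole of order at most $8g$ at $q$. It is therefore determined by its first $g^C$ Laurent coefficients, which are coordinates of the tangent vector.

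Differentiating relative periods shows that the value of $\Theta$ is characterized by the existence of meromorphic functions $\varphi_j$ with
$$\dot\alpha_j-\sum_k\Theta_{kj}\alpha_k=d\varphi_j,\qquad \varphi_j(o_l)=-\frac{\alpha_j}{d\lambda}(o_l)\,\dot z(o_l).$$
Here $\dot z(o_l)$ is the derivative of the coordinate $\lambda(o_l)$. The functions $\varphi_j$ have degree at most $Cg$, so this condition is definable. ∎

### 6.3. Bounded coordinates for thick surfaces

**Lemma 10.** *On an $\epsilon$-thick surface, $\lambda$ can be chosen so that $|z_k|\le\Lambda$ and $|z_k-z_l|\ge1/\Lambda$ for $k\ne l$, where $\Lambda=\exp L_\epsilon$.*

*Proof.* Write $L=L_\epsilon$, allowing its constant to increase. Essential nonperipheral curves in $X\setminus\Sigma$ have flat length at least $\epsilon$. The corresponding annuli therefore have modulus at most $\epsilon^{-2}$. Apply this to collars and to round annuli, subdivided at the points of $\Sigma$. In the hyperbolic metric of $X$, the injectivity radius is then at least $1/L$, and the zeros are $e^{-L}$-separated.

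We use this metric for the rest of the proof, and compute derivatives in coordinate discs of radius $1/L$. The diameter is at most $L$. By Cheeger's inequality, the first positive eigenvalue is at least $1/L$.

Let $G_a$ be the mean-zero solution of $\Delta G_a=2\pi(\delta_a-1/\mathrm{Area})$. Subtract a cut-off logarithm, and apply the eigenvalue bound and the local elliptic estimate. This gives
$$|G_a(z)-\log\operatorname{dist}(z,a)|\le L.$$

Choose $q$ at distance at least $1/L$ from $\Sigma$. Give $H^0(X,\mathcal O_X(8g\,q))$ the squared norm $\int|f|^2e^{16gG_q}$. Local representatives of unit sections, and their first three derivatives, are bounded by $e^L$.

Any $2$-jets of size at most one, at two points $a,a'$ at distance at least $\eta\in(0,1)$, are realized by a section of norm at most $e^L\eta^{-C}$. To see this, cut off the jets near the two points. Then apply Hörmander's $L^2$ estimate for $\bar\partial$, with the additional weight $e^{-6G_a-6G_{a'}}$. The weight forces the correction to vanish to order three at both points. After subtracting the curvature of the canonical bundle, the curvature is at least $8g-6-(2g-2)\ge1$ times the normalized area form, so the estimate applies.

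Now take a standard complex Gaussian section $f$. We use the fact that a linear map to $\mathbb C^k$, $k\le3$, with a right inverse of norm $B$ sends this Gaussian to a measure of density at most $CB^{2k}$.

With probability at least $0.9$, we have $\|f\|\le Cg$ and the leading coefficient at $q$ has modulus at least $e^{-L}$. The finite critical points then lie outside a disc of radius $e^{-L}$ about $q$. Outside this disc, $f$ and its first three derivatives are bounded by $e^L$.

At a given point there, the probability that $|f'|,|f''|\le2\eta$ is at most $e^L\eta^4$. Use a net of $e^L\eta^{-2}$ points, with a sufficiently small $\eta=e^{-L}$. Outside an event of probability $0.1$, we obtain $|f''|\ge\eta$ at every finite critical point and $|f'|\ge\eta$ on $\Sigma$. The critical points are then simple, and they and the zeros of $\omega$ are mutually $e^{-L}$-separated.

For a pair $a,a'$ with this separation, the probability that
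$$|f'(a)|,\ |f'(a')|,\ |f(a)-f(a')|\le2\eta'$$
is at most $e^L\eta'^6$. A net of $e^L\eta'^{-4}$ pairs suffices. For each member of the pair that is a fixed point of $\Sigma$, omit its derivative condition and its net. A sufficiently small $\eta'=e^{-L}$ makes the total probability less than $0.1$. Thus $\lambda=f$ works with positive probability. ∎

**Lemma 11.** *If $x$ is $\epsilon$-thick and $\epsilon\ge\exp(-g^C)$, there is $u_0\in\mathcal Q$ over $\iota_x(0)$ with $|u_0|,\|\Pi\|,\|\Pi^{-1}\|\le2^D$.*

*Proof.* Take $\lambda$ from Lemma 10; then $\Lambda\le2^D$. The part of Hurwitz space where the prescribed divisor is canonical is closed. Over a compact subset of it, the frames can be chosen bounded. Lemma 8 therefore gives a point of $\mathcal Q$ of norm at most $2^D$, with this $\lambda$ and with $\alpha_1=\varkappa\omega$ for some $\varkappa\ne0$.

By Lemma 8 again, the continuous functions $|\alpha_j/d\lambda|^2\prod_k|\lambda-z_k|$ are at most $2^D$ on $|\lambda|\le4\Lambda$. So $\alpha_j$ has $L^2$ norm at most $2^D$ there. On $|\lambda|>\Lambda$ it has a primitive. Cut off a suitably normalized primitive between $2\Lambda$ and $3\Lambda$. This gives a smooth closed representative of $[\alpha_j]$ of norm at most $2^D$. The harmonic representative has no larger norm.

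Join the zeros by lifts of paths in $|\lambda|\le2\Lambda$ that have length at most $2^D$ and stay $1/(4\Lambda)$ away from the critical values. On these paths, the mean value inequality bounds the integrals of both $\alpha_j$ and its harmonic representative by $2^D$. Hence $\|\Pi\|\le2^D$.

The normalization of the frame gives $|\det\Pi|\ge C^{-g}$, so $\|\Pi^{-1}\|\le2^D$. In particular, $|\varkappa|^{\pm1}\le2^D$. Rescale $\alpha_1$ and its symplectic partner so that $\alpha_1=\omega$, and take $b=\Pi^{-1}[\bar\omega]$. ∎

By Lemma 8, within distance $2^{-D}$ of $u_0$ the manifold $\mathcal Q$ is a holomorphic graph over its tangent space. On this neighbourhood $\Theta$, and hence $\Pi^{\pm1}$, is bounded by $2^D$.

In the frame $\Pi$, the differential of $\mathcal Q\to\mathcal L$ is $(\Theta e_1,\,db+\Theta b)$. It is definable and surjective. By Lemma 8, it has a right inverse of norm at most $2^D$.

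Compose $\mathcal Q\to\mathcal L$ with the retraction onto the slice $N$ along local $\mathrm{GL}_2(\mathbb C)$-orbits. This retraction writes the plane spanned by a pair as a graph over $T$. The inverse function theorem and Cauchy's estimates now give holomorphic maps
$$\pi:(\mathcal Q,u_0)\to(N,0),\qquad \varsigma:(N,0)\to(\mathcal Q,u_0),\qquad \pi\varsigma=\mathrm{id}.$$
They are defined on balls of radius at least $2^{-D}$ and have $C^2$ norms at most $2^D$. Locally, $\hat Y_k=\pi^{-1}Y_k^x$. In particular,
$$\operatorname{dist}(u_0,\hat Y_k)\ge2^{-D}d_k(x).\tag{8}$$

### 6.4. Proof of Proposition 4(a)

Let $V(u)$ be the shortest tangent vector to $\mathcal Q$ satisfying
$$\Theta(V)e_1=b,\qquad db(V)+\Theta(V)b=0.$$
This is a definable real-analytic vector field. Its trajectories project to the lines $(y+t\xi,\xi)$ in $\mathcal L$.

In the frame $\Pi$, let $\sigma_0$ be the coordinate projection with kernel $\mathcal F$. Write $\Theta_i$ for the action of $\Theta$ on $\mathbb V_i$, and put
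$$\sigma_{l+1}=V\sigma_l-\sigma_l\Theta_i(V),\qquad J=(\sigma_l)_{0\le l<\dim\mathbb V_i}.$$
Thus $J$ is definable. For a constant tensor $\Phi$, the vector $J\Pi^{-1}\Phi$ lists the derivatives of $\sigma_0\Pi^{-1}\Phi$ along a trajectory.

The generic rank of $J$ on a trajectory equals $\operatorname{codim}\mathcal K(y,\xi)$. This is the Wronskian criterion: once adding a derivative fails to increase the generic rank, the kernel is constant. Hence $\hat Y_0$ consists exactly of the points whose local trajectory lies in
$$W_0=\{\operatorname{rank}J<r\}.$$

Obtain $W_{l+1}$ from $W_l$ by deleting the points where $W_l$ is a $C^1$ submanifold and $V$ is not tangent to it. These sets are closed and semialgebraic, and they contain $\hat Y_0$.

The dimension of $W_l\setminus\hat Y_0$ drops at each step until the set is empty. Otherwise $V$ would be tangent along a relatively open smooth piece of it, and that piece would lie in $\hat Y_0$. Therefore
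$$W_{2m+1}=\hat Y_0.$$
In particular, all the sets $W_0,\dots,W_{2m+1}$ and all the $\hat Y_k$ are definable.

For each $\tau\ge2$ there is $\kappa>0$ such that
$$\operatorname{dist}(u,W_l)+\operatorname{dist}(u+tV(u),W_l)\ge\kappa t\qquad(0\le t\le\kappa)\tag{9}$$
whenever $u\in\mathcal Q$, $|u|\le\tau$ and $\operatorname{dist}(u,W_{l+1})\ge1/\tau$. Indeed, a sequence of counterexamples would accumulate at a point of $W_l\setminus W_{l+1}$ where $V$ is tangent. By Lemma 8, we can take $\kappa=\tau^{-D}$.

Let $u(t)$ be the trajectory from $u_0$. By Lemma 8, it exists for time $2^{-D}$. During this time, $u$, $\ddot u$, $\Pi^{\pm1}$ and the first $\dim\mathbb V_i$ derivatives of $\Pi^{-1}$ are bounded by $2^D$.

Taylor's formula and (9) give the following statement for $\tau\ge2^D$. If the trajectory is at distance at least $1/\tau$ from $W_{l+1}$ at some time, then within a further time $1/\tau$ it is, at some moment, at distance at least $\tau^{-D}$ from $W_l$.

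Start with (8) and $\tau=2^D/(\eta\rho)$, and iterate $2m+1$ times. Since $D^{2m+1}\le\exp\exp(g^C)$, we obtain $t_*\in[0,\rho/2]$ with
$$\operatorname{dist}(u(t_*),W_0)\ge(\eta\rho)^D.$$
By Lemma 8, the $r$-th singular value of $J$ at this point is at least $(\eta\rho)^D$. The kernel of $J\Pi^{-1}$ contains $\mathcal K_i$, which has codimension $r$, so it equals $\mathcal K_i$. Thus
$$\operatorname{dist}_x(\Phi,\mathcal K_i)\le(\eta\rho)^{-D}\,|J\Pi^{-1}\Phi|_{t=t_*}.$$

Finally, let $e$ be the constant right inverse noted after (3). Since $\Phi-e\,s_\Phi(t)\in\mathcal F_{x_t}$, we have
$$\sigma_0\Pi^{-1}\Phi=\sigma_0\Pi^{-1}e\,s_\Phi(t).$$
Leibniz's rule and Cauchy's estimates bound $|J\Pi^{-1}\Phi|_{t=t_*}$ by $\rho^{-D}\max_{|t|\le\rho}|s_\Phi(t)|$. This proves (a).

### 6.5. Proof of Proposition 4(b)

The set $\hat Y_k\setminus\hat Y_{k+1}$ is a definable complex submanifold. Suppose that $u,u'\in\hat Y_k$ satisfy
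$$|u|\le\tau,\qquad \operatorname{dist}(u,\hat Y_{k+1})\ge1/\tau,\qquad |u-u'|\le\tau^{-D}.$$
Compactness and Lemma 8 give the following bounds for their tangent projections:
$$\|\mathrm{pr}_u-\mathrm{pr}_{u'}\|\le\tau^D|u-u'|,\qquad |(1-\mathrm{pr}_u)(u'-u)|\le\tau^D|u-u'|^2.$$

By (8), these bounds apply to $u=\varsigma(w)$ and $u'=\varsigma(w')$, with $\tau=2^D/\eta$, once the exponent in the hypothesis $|w|,|w'|\le\eta^D$ is large enough.

Since $\pi$ is a submersion and $\hat Y_k=\pi^{-1}Y_k^x$ locally, the points $w,w'$ are smooth. The differentials of $\pi$ and $\varsigma$ carry the tangent spaces of these two sets into one another. Apply $\pi$, using $\pi\varsigma=\mathrm{id}$ and the $C^2$ bounds. This gives both inequalities in (b), and completes the proof of Proposition 4. ∎
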